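\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\mre}{Re}
\DeclareMathOperator{\capa}{cap}
\newcommand{\Bd}{\mathbb{B}_d}
\newcommand{\cBd}{\overline{\mathbb{B}}_d}
\newcommand{\Sd}{\mathbb{S}_d}
\newcommand{\En}{\mathcal{E}}

\begin{document}

\title[Carleson's theorem in the Drury--Arveson space]{A dimension-free Carleson theorem for the Drury--Arveson space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the boundary convergence of power series in the Drury--Arveson space, in finitely or infinitely many variables. We show that the homogeneous expansion of each function in the space converges on the unit sphere outside a set of Drury--Arveson capacity zero, and that every compact set of capacity zero is contained in a set of divergence. The maximal partial sum operator is bounded into $L^2(\mu)$ for every Carleson measure $\mu$, with a constant that does not depend on the number of variables. In one variable this is the Carleson--Hunt inequality in $L^2$. The main step is a Tauberian theorem which holds for all measures of linear growth.
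\end{abstract}

\maketitle

\section{Introduction}
The subject of this article is the convergence of power series
\begin{equation} \label{eq:series}
f(z) = \sum_{n=0}^\infty f_n(z), \qquad f_n(z) = \sum_{|\alpha| = n} a_\alpha z^\alpha,
\end{equation}
on the boundary $\Sd$ of the unit ball $\Bd \subset \mathbb{C}^d$. We allow $1 \leq d \leq \infty$, where $\mathbb{C}^\infty$ means $\ell^2$. The function $f$ will belong to the \textit{Drury--Arveson space} $H^2_d$,
$$\|f\|^2 = \sum_\alpha \frac{\alpha!}{|\alpha|!} |a_\alpha|^2 < \infty,$$
whose reproducing kernel is $K_w(z) = (1 - \langle z, w \rangle)^{-1}$. This space plays the role of the Hardy space in multivariable operator theory \cite{Arveson}, and $H^2_\infty$ is universal among separable complete Pick spaces \cite{AglerMcCarthy}.

In one variable there are two classical models. If $f \in H^2_1$, then $f$ has radial limits almost everywhere by Fatou's theorem, and the series \eqref{eq:series} converges almost everywhere by Carleson's theorem \cite{Carleson, Hunt}. If $f$ lies in the Dirichlet space, then Beurling \cite{Beurling} proved that both statements hold outside a set of logarithmic capacity zero.

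Chalmoukis and Hartz \cite{CH} introduced a capacity for $H^2_d$, $d < \infty$, and proved the analogue of Fatou's theorem: radial limits, and even Kor\'anyi limits, exist outside a set of capacity zero, and this is sharp. The question that we answer is whether the analogue of Carleson's theorem holds. As far as we know, it has not been settled for any $d \geq 2$.

Standard methods give two partial results. Carleson's theorem on complex lines shows that \eqref{eq:series} converges almost everywhere on each circle $\{e^{it}\zeta : t \in \mathbb{R}\}$, $\zeta \in \Sd$. The method of Salem and Zygmund \cite{SalemZygmund} gives convergence outside a set of zero capacity for the kernel $|1 - \langle z, w\rangle|^{-1}$, the type of capacity used by Ahern and Cohn \cite{AhernCohn} for boundary limits. To see what is missed, consider the curve $t \mapsto (e^{it}, 1)/\sqrt{2}$ in $\mathbb{S}_2$. It meets each of the circles at most once, and it has capacity zero for the kernel $|1 - \langle z, w\rangle|^{-1}$. Thus neither result yields a single point of convergence on it, although its Drury--Arveson capacity is positive.

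We need some notation to state the results. Each $f_n$ is continuous on the closed ball $\cBd$, where we put
$$S_L f = \sum_{n=0}^L f_n, \qquad S^* f = \sup_{L \geq 0} |S_L f|.$$
A \textit{polynomial} is an element of $H^2_d$ with finitely many non-zero parts $f_n$. All measures are finite positive Borel measures. Following \cite{CH}, the energy of a measure $\nu$ on $\cBd$ is
$$\En(\nu) = \sum_{n=0}^\infty \iint \langle z, w \rangle^n \, d\nu(z) \, d\nu(w) \in [0, \infty],$$
a series with non-negative terms. For $E \subset \Sd$, let $\capa(E)$ be the supremum of $1/\En(\nu)$ over the probability measures $\nu$ with compact support in $E$, and let
$$\capa^*(E) = \inf \{ \capa(G) \, : \, G \supset E, \; G \textrm{ open in } \Sd \}.$$
The term \textit{quasi-everywhere} refers to this outer capacity. Throughout, $C$ and the constants implicit in the symbol $\lesssim$ are absolute. In particular, they do not depend on $d$.

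\begin{theorem} \label{thm:conv}
Let $1 \leq d \leq \infty$ and $f \in H^2_d$. Then the series \eqref{eq:series} converges quasi-everywhere on $\Sd$, and
$$\capa^* (\{ \zeta \in \Sd \, : \, S^* f(\zeta) > \lambda \}) \leq C \frac{\|f\|^2}{\lambda^2}, \quad \lambda > 0.$$
\end{theorem}

For finite $d$, the Borel sets of capacity zero are precisely the sets which are null for all Henkin measures of the multiplier algebra of $H^2_d$ \cite[Theorem~1.3]{CH}. The series therefore converges almost everywhere with respect to every such measure. The exceptional sets in Theorem~\ref{thm:conv} are of the correct size.

\begin{theorem} \label{thm:sharp}
Let $1 \leq d \leq \infty$, and let $E \subset \Sd$ be compact with $\capa(E) = 0$. Then there is an $f \in H^2_d$ such that $S^* f = \infty$ at every point of $E$.
\end{theorem}

For finite $d$, Theorem~\ref{thm:sharp} already follows from \cite[Theorem~1.2]{CH}. We include a short proof which covers $d = \infty$. Theorem~\ref{thm:conv} will be derived from the following stronger inequality.

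\begin{theorem} \label{thm:energy}
For $1 \leq d \leq \infty$, $f \in H^2_d$, and every measure $\nu$ on $\cBd$ of finite energy,
$$\int S^* f \, d\nu \leq C \|f\| \, \En(\nu)^{1/2}.$$
\end{theorem}

\begin{corollary} \label{cor:carleson}
Let $1 \leq d \leq \infty$ and $f \in H^2_d$.
\begin{enumerate}
\item[(a)] Let $\mu$ be a Carleson measure on $\cBd$, that is, $\|p\|_{L^2(\mu)} \leq c_\mu \|p\|$ for all polynomials $p$. Then
$$\|S^* f\|_{L^2(\mu)} \leq C c_\mu \|f\|,$$
and \eqref{eq:series} converges $\mu$-almost everywhere.
\item[(b)] If $b \colon \mathbb{D} \to \Bd$ is holomorphic, with boundary values $b^*$, then the series $\sum_n f_n(b^*(e^{it}))$ converges for almost every $t$.
\end{enumerate}
\end{corollary}

\begin{remark}
The kernel of a separable normalized complete Pick space $\mathcal{K}$ on a set $Y$ has the form $(1 - \langle b(x), b(y)\rangle)^{-1}$ for some $b \colon Y \to \mathbb{B}_\infty$, and $f \mapsto f \circ b$ is a co-isometry of $H^2_\infty$ onto $\mathcal{K}$ \cite{AglerMcCarthy}. Carleson measures for $\mathcal{K}$ push forward to Carleson measures for $H^2_\infty$. Hence part (a) gives a maximal inequality for the expansions $\sum_n f_n \circ b$ in all of these spaces, with one and the same constant. This is our reason for including $d = \infty$.
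\end{remark}

The heart of the matter is a Tauberian theorem which involves only the growth of the measure. For $z, w \in \cBd$, let
$$\rho(z,w) = |1 - \langle z, w \rangle|, \quad B(z, \ell) = \{ w \in \cBd \, : \, \rho(z,w) \leq \ell \}, \quad \Theta_\nu(z) = \sup_{\ell > 0} \frac{\nu(B(z,\ell))}{\ell}.$$

\begin{theorem} \label{thm:tauber}
Let $1 \leq d \leq \infty$, $f \in H^2_d$, and $r_L = 1 - 1/L$. If $\nu$ is a measure on $\cBd$ with $\int \Theta_\nu \, d\nu < \infty$, then
$$\int \sup_{L \geq 1} |S_L f(z) - f(r_L z)| \, d\nu(z) \leq C \|f\| \left( \int \Theta_\nu \, d\nu \right)^{1/2},$$
and $S_L f(z) - f(r_L z) \to 0$ for $\nu$-almost every $z$.
\end{theorem}

The comparison of partial sums with Abel means goes back to Fej\'er. Perfekt \cite{Perfekt} carried it out for Hilbert space-valued series in one variable, in order to treat the Dirichlet space of the polydisc. We too pass through vector-valued series in one variable. However, the comparison in Dirichlet spaces holds at every point and follows from the Cauchy--Schwarz inequality, whereas Theorem~\ref{thm:tauber} contains Carleson's theorem. We do not reprove the latter; we use it in the variational form of Oberlin, Seeger, Tao, Thiele, and Wright \cite{OSTTW}. That result handles measures carried by a thin tube around one circle. To combine different tubes without any doubling property of the sphere, we sort the scales at each point by the density of the measure, a device reminiscent of C.~Fefferman's proof of Carleson's theorem \cite{Fefferman}.

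\section{Preliminaries} \label{sec:prelim}
\subsection{Energy and the radial maximal function}
For $f \in H^2_d$ there are unique symmetric tensors $\xi_n \in (\mathbb{C}^d)^{\otimes n}$ such that
\begin{equation} \label{eq:tensor}
f_n(z) = \langle z^{\otimes n}, \xi_n \rangle, \qquad \|f\|^2 = \sum_{n} \|\xi_n\|^2.
\end{equation}
In particular, polynomials are Lipschitz on $\cBd$. Since $\En(\nu) = \sum_n \| \int w^{\otimes n} \, d\nu(w) \|^2$, the number $\En(\nu)^{1/2}$ is the norm of the functional $p \mapsto \int p \, d\nu$ on the polynomials. When it is finite, the function
$$U_\nu(z) = \int \frac{d\nu(w)}{1 - \langle z, w \rangle}, \quad z \in \Bd,$$
belongs to $H^2_d$, and $\|U_\nu\|^2 = \En(\nu)$.

Let $Rf(z) = \sup_{0 \leq r < 1} |f(rz)|$. The next lemma is a radial version of the maximal inequality of \cite{CH}. We prove it to display the absolute constants. The proof combines the classical linearization of Kolmogorov, Seliverstov, and Plessner with the positivity of $\mre K_w(z)$, which is also central in \cite{ARS, CH}.

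\begin{lemma} \label{lem:radial}
If $f \in H^2_d$ and $\En(\nu) < \infty$, then
$$\int Rf \, d\nu \leq 8 \|f\| \, \En(\nu)^{1/2}, \qquad \int \Theta_\nu \, d\nu \leq 32 \, \En(\nu).$$
\end{lemma}
\begin{proof}
The function $P(u) = \mre (1-u)^{-1}$ is positive and harmonic in $\mathbb{D}$. If $|u| \leq s < 1$, the pseudohyperbolic distance between $u$ and $su$ is at most $|u|/(1 + |u| + |u|^2) \leq 1/3$, so that $P(su) \leq 2P(u)$ by Harnack's inequality. Consequently,
\begin{equation} \label{eq:harnack}
P(rsu) \leq 2P(ru) + 2P(su), \quad 0 \leq r, s < 1, \; |u| \leq 1.
\end{equation}
Let $r \colon \cBd \to [0,1)$ and $\varepsilon \colon \cBd \to \{-1,1\}$ be simple Borel functions, and set $g_\varepsilon = \int \varepsilon(z) K_{r(z)z} \, d\nu(z)$. By positivity and \eqref{eq:harnack},
$$\|g_\varepsilon\|^2 \leq \|g_1\|^2 = \iint P(r(z) r(w) \langle z, w \rangle) \, d\nu(z) \, d\nu(w) \leq 4 \mre \langle U_\nu, g_1 \rangle.$$
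Hence $\|g_\varepsilon\| \leq \|g_1\| \leq 4 \En(\nu)^{1/2}$, and
$$\int \varepsilon(z) \mre f(r(z) z) \, d\nu(z) = \mre \langle f, g_\varepsilon \rangle \leq 4 \|f\| \, \En(\nu)^{1/2}.$$
Apply this to $f$ and $if$, and optimize over $r$ and $\varepsilon$, to obtain the first inequality.

If $|u| \leq 1$ and $|1-u| \leq \ell \leq 1$, then $P((1-\ell)u) \geq \ell/(2\ell)^2$. Moreover, $\nu(\cBd) = U_\nu(0)$. Thus $\Theta_\nu \leq 4 R U_\nu$, and the second inequality follows from the first.
\end{proof}

The function $\rho^{1/2}$ satisfies the triangle inequality on $\cBd$ \cite[Proposition~5.1.2]{Rudin}. On $\Sd$ we shall also use
$$\kappa(z,w) = 1 - |\langle z, w \rangle| = \frac{1}{2} \min_{t} |e^{it} z - w|^2,$$
which measures the distance between the circles through $z$ and $w$. By the second expression, $\kappa^{1/2}$ also satisfies the triangle inequality.

\subsection{Vector-valued Fourier series}
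Let $\mathcal{H}$ be a Hilbert space and $\mathbb{T} = \mathbb{R}/2\pi\mathbb{Z}$. We write $|t - t'|$ for the distance in $\mathbb{T}$. The $3$-variation of a sequence $(y_L)$ in $\mathcal{H}$ is the supremum of $(\sum_k \|y_{L_{k+1}} - y_{L_k}\|^3)^{1/3}$ over all $L_1 < L_2 < \cdots$. For a trigonometric polynomial $F \colon \mathbb{T} \to \mathcal{H}$, let $VF(\theta)$ denote the $3$-variation of
$$F_L(\theta) = \sum_{n=1}^L \widehat{F}(n) e^{in\theta}, \quad L \geq 0.$$
The variation norm Carleson theorem \cite{OSTTW} states that the $r$-variation of the Fourier partial sums of a scalar function is bounded on $L^p(\mathbb{T})$ when $r > 2$ and $r/(r-1) < p < \infty$. With $r = 3$, and after applying the Riesz projection, it gives that
\begin{equation} \label{eq:variation}
\|VF\|_{L^p(\mathbb{T})} \leq C_p \|F\|_{L^p(\mathbb{T}, \mathcal{H})}, \quad 3/2 < p < \infty,
\end{equation}
for $\mathcal{H} = \mathbb{C}$. The usual Marcinkiewicz--Zygmund argument extends \eqref{eq:variation} to every $\mathcal{H}$. Indeed, we may assume that $\dim \mathcal{H} < \infty$. If $g$ is a standard complex Gaussian vector in $\mathcal{H}$, then $\|y\| = c \, \mathbb{E} |\langle y, g \rangle|$ for an absolute constant $c$. Hence $VF \leq c \, \mathbb{E} V\langle F, g \rangle$ by Minkowski's inequality, and it remains to apply the scalar result to $\langle F, g \rangle$.

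A sequence of finite variation has small metric entropy. As in Bourgain's work \cite{Bourgain}, this can be exploited by chaining.

\begin{lemma} \label{lem:chain}
Let $y_0 = 0, y_1, y_2, \ldots$ be a finite sequence in $\mathcal{H}$ with $3$-variation $V$. Let $\sigma$ be a measure on a finite set $X$, and let $v_x \in \mathcal{H}$, $\|v_x\| \leq 1$, for $x \in X$. Put
$$\tau = \sigma(X), \qquad e = \iint |\langle v_x, v_{x'} \rangle| \, d\sigma(x) \, d\sigma(x').$$
Then
$$\int \max_L |\langle y_L, v_x \rangle| \, d\sigma(x) \lesssim V (e \tau)^{1/3}.$$
\end{lemma}
\begin{proof}
For a finite set $\Delta \subset \mathcal{H}$ we have that
\begin{equation} \label{eq:finitemax}
\int \max_{y \in \Delta} |\langle y, v_x \rangle| \, d\sigma(x) \leq \Big( \sum_{y \in \Delta} \|y\|^2 \Big)^{1/2} e^{1/2}.
\end{equation}
To see this, partition $X$ into sets $X_y$ on which the maximum is attained by $y$. For suitable unimodular numbers $\omega_x$, the left-hand side equals $\sum_y \langle y, \int_{X_y} \omega_x v_x \, d\sigma \rangle$, and $\sum_y \|\int_{X_y} \omega_x v_x \, d\sigma\|^2 \leq e$.

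We may assume that $V = 1$ and $e > 0$. For $k \geq 0$, let $P_k \ni 0$ be a maximal subset of $\{y_L\}$ whose points are at mutual distances greater than $2^{-k}$. Then $P_0 = \{0\}$, and $P_k$ has at most $8^k + 1$ elements. Join each point of $P_k$ to a nearest point of $P_{k-1}$, and let $\Delta_k$ be the set of the resulting differences. Its elements have norm at most $2^{1-k}$. For any $J \geq 0$, each $y_L$ is the sum of one vector from each of $\Delta_1, \ldots, \Delta_J$ and a vector of norm at most $2^{-J}$. By \eqref{eq:finitemax}, the integral to be estimated is therefore
$$\lesssim \sum_{k=1}^J 2^{k/2} e^{1/2} + 2^{-J} \tau \lesssim 2^{J/2} e^{1/2} + 2^{-J} \tau.$$
Since $e \leq \tau^2$, we can choose $J \geq 0$ so that $8^J$ is comparable to $\tau^2/e$.
\end{proof}

The following lemma is the only place where \eqref{eq:variation} is used. The factor $\eta^{1/3}$, gained from the approximate orthogonality of the vectors, will be essential.

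\begin{lemma} \label{lem:packets}
Let $\sigma$ be a measure on a finite set $X$. For each $x \in X$, let $t_x \in \mathbb{T}$, $0 < \lambda_x \leq 1$, and $v_x \in \mathcal{H}$, $\|v_x\| \leq 1$. Let $\psi_x \colon \mathbb{Z} \to \mathbb{R}$ have total variation at most $1$, and be supported on a set of at most $1/\lambda_x$ positive integers. Suppose that the sets $W_x = \{x' : |t_{x'} - t_x| \leq 2\lambda_x\}$ satisfy
$$\sigma(W_x) \leq \beta \lambda_x, \qquad \int_{W_x} |\langle v_x, v_{x'} \rangle| \, d\sigma(x') \leq \eta \beta \lambda_x, \quad x \in X.$$
Then, for $q = 9/5$ and $q = 9/4$, the function
$$G(\theta) = \int \sum_n \psi_x(n) e^{in(\theta - t_x)} v_x \, d\sigma(x)$$
satisfies
$$\|G\|_{L^q(\mathbb{T}, \mathcal{H})} \lesssim \eta^{1/3} \beta^{1 - 1/q} \sigma(X)^{1/q}.$$
\end{lemma}
\begin{proof}
For a trigonometric polynomial $F \colon \mathbb{T} \to \mathcal{H}$,
$$\frac{1}{2\pi} \int_{\mathbb{T}} \langle F, G \rangle \, d\theta = \int \sum_n \psi_x(n) \langle \widehat{F}(n) e^{int_x}, v_x \rangle \, d\sigma(x).$$
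Let $I_x$ be the arc $\{\theta : |\theta - t_x| \leq \lambda_x\}$. For $\theta \in I_x$, the sequence $\psi_x(n) e^{in(t_x - \theta)}$ has total variation at most $2$. Summation by parts thus bounds the inner sum by $2 \max_L |\langle F_L(\theta), v_x \rangle|$, for every $\theta \in I_x$. We average this bound over $I_x$, and for each $\theta$ we apply Lemma~\ref{lem:chain} to the measure $\lambda_x^{-1} \chi_{I_x}(\theta) \, d\sigma(x)$. Denoting the corresponding quantities by $\tau(\theta)$ and $e(\theta)$, we find that
$$\left| \int_{\mathbb{T}} \langle F, G \rangle \, d\theta \right| \lesssim \int_{\mathbb{T}} VF(\theta) \, (e(\theta) \tau(\theta))^{1/3} \, d\theta.$$
The exponents $9/5$ and $9/4$ are dual to each other, and both exceed $3/2$. Hence \eqref{eq:variation} yields $\|G\|_q \lesssim \|(e\tau)^{1/3}\|_q$.

If $I_x \cap I_{x'} \neq \emptyset$ and $\lambda_{x'} \leq \lambda_x$, then $x' \in W_x$. Expand $e$ as a double integral and $\tau^3$ as a triple integral, arrange the arcs by decreasing length, and bound the length of their intersection by that of the shortest arc. The hypotheses then give that
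$$\int_{\mathbb{T}} e \, d\theta \leq 4 \eta \beta \sigma(X), \qquad \int_{\mathbb{T}} \tau^3 \, d\theta \leq 12 \beta^2 \sigma(X).$$
Since $\int \tau \, d\theta = 2\sigma(X)$, it follows that $\int \tau^s \, d\theta \lesssim \beta^{s-1} \sigma(X)$ for $1 \leq s \leq 3$. We take $s = q/(3-q) \in \{3/2, 3\}$. By H\"older's inequality,
\begin{equation*}
\int_{\mathbb{T}} (e\tau)^{q/3} \, d\theta \leq \left( \int_{\mathbb{T}} e \, d\theta \right)^{q/3} \left( \int_{\mathbb{T}} \tau^s \, d\theta \right)^{1 - q/3} \lesssim \eta^{q/3} \beta^{q-1} \sigma(X). \qedhere
\end{equation*}
\end{proof}

\section{Partial sums within a dyadic block} \label{sec:block}
This section is devoted to the following estimate.

\begin{proposition} \label{prop:block}
Let $N \geq 1$ be a power of $2$, and let $f = \sum_{N \leq n < 2N} f_n \in H^2_d$. If $\nu$ is a measure on $\cBd$ with $\int \Theta_\nu \, d\nu < \infty$, then
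$$\int S^* f \, d\nu \lesssim \|f\| \left( \int \Theta_\nu \, d\nu \right)^{1/2}.$$
\end{proposition}

For $N = 1$ this is immediate, because $S^* f \leq \|f\|$ and $\nu(\cBd) \leq 2\Theta_\nu(z)$ for all $z$. From now on $N \geq 2$ and $f$ are fixed.

\subsection{Reduction to a finite subset of the sphere}
For a measure $\sigma$ on $\Sd$, let
$$\Theta(z) = \sup_{\ell \geq 1/N} \frac{\sigma(B(z,\ell))}{\ell}.$$
We claim that it is enough to prove that
\begin{equation} \label{eq:discrete}
\int S^* f \, d\sigma \lesssim \|f\| \left( \int \Theta \, d\sigma \right)^{1/2}
\end{equation}
for all finitely supported $\sigma$ on $\Sd$. By monotone convergence, \eqref{eq:discrete} then holds also when $\sigma$ is carried by a countable set.

Given $\nu$ and $0 < \varepsilon \leq 1/N$, choose a Borel map $\pi \colon \cBd \setminus \{0\} \to \Sd$ with countable range such that $|\pi(z) - z/|z|| \leq \varepsilon$. Let $\sigma$ be the image of $|z|^N \, d\nu(z)$ under $\pi$. Put $h(z) = 1 + N(1 - |z|)$, so that $|z|^N \leq \exp(1 - h(z))$ and $\rho(z, \pi(z)) \leq h(z)/N$. If $\ell \geq 1/N$ and $\rho(\pi(z), \pi(w)) \leq \ell$, then $\rho(z,w) \leq 9 \ell h(z) h(w)$ by the triangle inequality. Grouping the points $w$ according to the integer part $k$ of $h(w)$, we obtain that
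$$\sigma(B(\pi(z), \ell)) \leq \sum_{k \geq 1} \exp(1-k) \, \nu(B(z, 9(k+1) \ell h(z))) \lesssim h(z) \Theta_\nu(z) \ell.$$
As $|z|^N h(z) \leq 1$, this shows that $\int \Theta \, d\sigma \lesssim \int \Theta_\nu \, d\nu$. Summation by parts gives $S^* f(z) \leq |z|^N S^* f(z/|z|)$, and $S^* f$ is Lipschitz. Thus Proposition~\ref{prop:block} follows from \eqref{eq:discrete} upon letting $\varepsilon \to 0$.

Fix, then, a measure $\sigma$ with finite support $X \subset \Sd$. For $j \in \mathbb{Z}$, let
$$X_j = \{ z \in X \, : \, 2^{j-1} < \Theta(z) \leq 2^j \}, \qquad \sigma_j = \sigma|_{X_j}, \qquad s_j = 2^j \sigma(X_j).$$
Note that $\sum_j s_j \leq 2 \int \Theta \, d\sigma$. Summing over dyadic annuli, we also have that
\begin{equation} \label{eq:tail}
\int_{\rho(z,w) > \ell} \frac{d\sigma(w)}{\rho(z,w)^2} \leq \frac{4\Theta(z)}{\ell}, \quad \ell \geq 1/N.
\end{equation}

\subsection{Decomposition according to density}
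For an integer $m \geq 0$, define the tube
$$T_m(z, \ell) = \{ w \in \Sd \, : \, N\kappa(z,w) \leq 2m, \; \rho(z,w) \leq \ell \}.$$
By a \textit{length} we mean one of the numbers $1/N, 2/N, 4/N, \ldots$. For $z \in X_j$, let $\ell_m(z)$ be the least length such that
\begin{equation} \label{eq:light}
\sigma_j(T_m(z, \ell)) \leq 2^{j-m} \ell \quad \textrm{for all lengths } \ell \geq \ell_m(z).
\end{equation}
Then $1/N = \ell_0(z) \leq \ell_1(z) \leq \cdots$, and $\ell_m(z) \to \infty$ because $\sigma(\{z\}) > 0$. Let
$$A_0 = X, \qquad A_m = \{ z \in X \, : \, \ell_{m-1}(z) < \min(1, \ell_m(z)) \}, \quad m \geq 1.$$
By minimality,
\begin{equation} \label{eq:heavy}
\sigma_j(T_m(z, \ell_m(z)/2)) > 2^{j-m-1} \ell_m(z), \quad z \in A_m \cap X_j, \; m \geq 1.
\end{equation}

For $z \in X$, choose $N \leq L(z) < 2N$ and $|\omega(z)| = 1$ so that $S^* f(z) = \omega(z) S_{L(z)} f(z)$. Fix a smooth non-increasing function $\varphi$ which equals $1$ on $(-\infty, 0]$ and $0$ on $[1, \infty)$. Define
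\begin{align*}
\psi_{0,z}(n) &= \varphi((n - L(z))/N) - \varphi(2n/N - 1), \\
\psi_{m,z}(n) &= \varphi(\ell_m(z)(n - L(z))) - \varphi(\ell_{m-1}(z)(n - L(z))), \quad m \geq 1.
\end{align*}
These functions are bounded by $1$ and have total variation at most $2$. The function $\psi_{0,z}$ vanishes outside $(N/2, 3N)$. For $m \geq 1$, $\psi_{m,z}$ vanishes outside
$$(L(z), L(z) + 1/\ell_{m-1}(z)) \subset (N, 3N),$$
and it vanishes at all integers unless $z \in A_m$. For integers $n \geq N$, the sum $\sum_m \psi_{m,z}(n)$ equals $1$ if $n \leq L(z)$, and $0$ otherwise.

For $U \subset X$, consider the vector
$$\Xi_m(U) = \left( \int_U \omega(z) \psi_{m,z}(n) z^{\otimes n} \, d\sigma(z) \right)_{n \geq 0} \in \bigoplus_{n \geq 0} (\mathbb{C}^d)^{\otimes n}.$$
By \eqref{eq:tensor} and the Cauchy--Schwarz inequality,
$$\int S^* f \, d\sigma \leq \|f\| \sum_{m \geq 0} \|\Xi_m(A_m)\|.$$
Hence \eqref{eq:discrete} is a consequence of the estimate
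\begin{equation} \label{eq:goal}
\|\Xi_m(A_m)\|^2 \lesssim (m+1)^2 \, 2^{-m/18} \int \Theta \, d\sigma, \quad m \geq 0,
\end{equation}
to which we now turn. We have that
$$\langle \Xi_m(U), \Xi_m(U') \rangle = \int_U \int_{U'} \omega(z) \overline{\omega(z')} \Phi_m(z,z') \, d\sigma(z') \, d\sigma(z),$$
where
$$\Phi_m(z,z') = \sum_n \psi_{m,z}(n) \psi_{m,z'}(n) \langle z, z' \rangle^n.$$
Suppose that $\ell_m(z), \ell_m(z') \leq \ell$. As a function of a real variable, $\psi_{m,z} \psi_{m,z'}$ has a second derivative of $L^1$-norm $\lesssim \ell$. Two summations by parts therefore give
\begin{equation} \label{eq:kernel}
|\Phi_m(z,z')| \lesssim \frac{\ell}{\rho(z,z')^2}.
\end{equation}
For $m = 0$ we may take $\ell = 1/N$, and we also have that $|\Phi_0| \leq 3N$. By \eqref{eq:tail}, $\int |\Phi_0(z,z')| \, d\sigma(z') \lesssim \Theta(z)$, which proves \eqref{eq:goal} for $m = 0$.

\subsection{Interaction with one tube}
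For the remainder of the section we fix $m \geq 1$, and write $\Xi = \Xi_m$ and $\psi_z = \psi_{m,z}$.

\begin{lemma} \label{lem:tube}
Let $U \subset A_m \cap X_j$ and $U' \subset A_m \cap X_{j'}$. Suppose that there is a point $w \in \Sd$ such that $N\kappa(z,w) \leq 8m$ for all $z \in U$. Then
$$|\langle \Xi(U), \Xi(U') \rangle| \lesssim m^2 \, 2^{-2m/3} \, 2^{(5j + 4j')/9} \, \sigma(U)^{4/9} \sigma(U')^{5/9}.$$
\end{lemma}
\begin{proof}
Let $D_k = 2^{k+6} m$. We split $U'$ into the set $U'_0$ on which $N\kappa(\cdot, w) \leq D_0$, and the sets $U'_k$, $k \geq 1$, on which $D_k/2 < N\kappa(\cdot, w) \leq D_k$. Fix a $k$ for which $U'_k$ is non-empty, and write $D = D_k$. The plan is to write $\langle z, z' \rangle^n$ in terms of inner products of vectors which do not depend on $n$.

First, there are vectors $x(z)$, $x'(z')$ of norm at most $1$ such that
\begin{equation} \label{eq:factor1}
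\langle z, z' \rangle^{N/2} = \gamma_k \langle x(z), x'(z') \rangle, \quad z \in U, \; z' \in U'_k,
\end{equation}
where $\gamma_0 = 1$ and $\gamma_k = \exp(-D_k/32)$ for $k \geq 1$. For $k = 0$ we take tensor powers of $z$ and $z'$. For $k \geq 1$, let $H$ be the self-adjoint operator which fixes $w$ and acts as multiplication by $2^{-1/2}$ on $w^\perp$. Then $\langle z, z' \rangle = \langle H^{-1} z, H z' \rangle$, and
$$|H^{-1} z|^2 \leq 1 + 2\kappa(z,w) \leq 1 + \frac{16m}{N}, \qquad |Hz'|^2 \leq 1 - \frac{\kappa(z',w)}{2} \leq 1 - \frac{D}{4N}.$$
The product of these two bounds, raised to the power $N/4$, is at most $\exp(4m - D/16) \leq \gamma_k$. We may thus take $x(z)$ and $x'(z')$ to be constant multiples of $(H^{-1}z)^{\otimes N/2}$ and $(Hz')^{\otimes N/2}$.

Next, put $\delta = D/N$, so that $\kappa(z,w) \leq \delta$ on $U \cup U'_k$. Write each point of this set as $z = e^{-it_z} \tilde{z}$, where $\langle \tilde{z}, w \rangle = 1 - \kappa(z,w)$. Then $|\tilde{z} - w|^2 = 2\kappa(z,w)$, and for $z, z' \in U \cup U'_k$,
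\begin{equation} \label{eq:factor2}
\langle \tilde{z}, \tilde{z}' \rangle - 1 = \langle \tilde{z} - w, \tilde{z}' - w \rangle - \kappa(z,w) - \kappa(z',w) = 4\delta \langle a(z), a'(z') \rangle,
\end{equation}
where the vectors
$$a(z) = \left( \frac{\tilde{z} - w}{2\sqrt{\delta}}, \, -\frac{\kappa(z,w)}{2\delta}, \, \frac{1}{2} \right), \qquad a'(z') = \left( \frac{\tilde{z}' - w}{2\sqrt{\delta}}, \, \frac{1}{2}, \, -\frac{\kappa(z',w)}{2\delta} \right)$$
have norm at most $1$. In particular,
\begin{equation} \label{eq:rhot}
\rho(z,z') \leq |t_z - t_{z'}| + 4D/N, \quad z, z' \in U \cup U'_k.
\end{equation}

Partition the integers of $[N, 3N)$ into at most $3D$ intervals of diameter at most $1/\delta$. Let $I$ be one of them, with least element $M \geq N$. For integers $s \geq 0$, let
$$c_s(n) = \binom{n - M}{s} (4\delta)^s, \quad n \in I,$$
and $c_s(n) = 0$ for $n \notin I$. On $I$, the sequence $c_s$ is non-decreasing and bounded by $4^s/s!$. By \eqref{eq:factor1}, \eqref{eq:factor2}, and the binomial theorem,
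$$\omega(z) \overline{\omega(z')} \langle z, z' \rangle^n = \gamma_k \sum_{s \geq 0} c_s(n) e^{-in(t_z - t_{z'})} \langle v_z, v'_{z'} \rangle, \quad n \in I, \; z \in U, \; z' \in U'_k,$$
where
\begin{align*}
v_z &= \omega(z) e^{iNt_z/2} \, x(z) \otimes \tilde{z}^{\otimes (M - N/2)} \otimes a(z)^{\otimes s}, \\
v'_{z'} &= \omega(z') e^{iNt_{z'}/2} \, x'(z') \otimes (\tilde{z}')^{\otimes (M - N/2)} \otimes a'(z')^{\otimes s}.
\end{align*}
These vectors depend on $I$ and $s$, but not on $n$. Parseval's formula now gives
\begin{equation} \label{eq:parseval}
\langle \Xi(U), \Xi(U'_k) \rangle = \gamma_k \sum_I \sum_{s \geq 0} \frac{1}{2\pi} \int_{\mathbb{T}} \langle G_{I,s}, G'_{I,s} \rangle \, d\theta,
\end{equation}
where
\begin{align*}
G_{I,s}(\theta) &= \int_U \sum_n c_s(n) \psi_z(n) e^{in(\theta - t_z)} v_z \, d\sigma(z), \\
G'_{I,s}(\theta) &= \int_{U'_k} \sum_n \psi_{z'}(n) e^{in(\theta - t_{z'})} v'_{z'} \, d\sigma(z').
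\end{align*}

We apply Lemma~\ref{lem:packets} on $U$, with $\lambda_z = \ell_{m-1}(z) \in [1/N, 1)$. The sequence $c_s \psi_z$ is supported on at most $1/\lambda_z$ positive integers, and it has total variation $\lesssim 4^s/s!$. By \eqref{eq:rhot}, $W_z \subset X_j \cap B(z, 6D\lambda_z)$, so that $\sigma(W_z) \leq 6D 2^j \lambda_z$. Choose a length $\ell \in [6D\lambda_z, 12D\lambda_z)$. By \eqref{eq:light},
$$\sigma(W_z \cap T_{m-1}(z, \ell)) \leq 2^{1-m} \cdot 12 D 2^j \lambda_z.$$
For the remaining points $y \in W_z$ we have that $N\kappa(z,y) > 2(m-1)$, and therefore
$$|\langle v_z, v_y \rangle| \leq |\langle z, y \rangle|^{N/2} \leq \exp(-N\kappa(z,y)/2) \leq 2^{1-m}.$$
Thus the hypotheses of Lemma~\ref{lem:packets} hold with $\beta = 18D2^j$ and $\eta = 2^{1-m}$. The same verification applies on $U'_k$, with $j'$ in place of $j$. We conclude that
\begin{align*}
\|G_{I,s}\|_{9/4} &\lesssim \frac{4^s}{s!} \, 2^{-m/3} (D2^j)^{5/9} \sigma(U)^{4/9}, \\
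\|G'_{I,s}\|_{9/5} &\lesssim 2^{-m/3} (D2^{j'})^{4/9} \sigma(U')^{5/9}.
\end{align*}
By H\"older's inequality, \eqref{eq:parseval} yields
$$|\langle \Xi(U), \Xi(U'_k) \rangle| \lesssim \gamma_k D_k^2 \, 2^{-2m/3} \, 2^{(5j+4j')/9} \, \sigma(U)^{4/9} \sigma(U')^{5/9}.$$
Finally, $\sum_k \gamma_k D_k^2 \lesssim m^2$.
\end{proof}

\subsection{Summation over the tubes}
\begin{proof}[Proof of Proposition~\ref{prop:block}]
It remains to prove \eqref{eq:goal} for our fixed $m \geq 1$.

We partition each set $A_m \cap X_j$ into a family $\mathcal{Q}_j$ of clusters by the Vitali procedure. Among the points not yet assigned to a cluster, select a point $w$ for which $\ell_m(w)$ is largest. The new cluster $Q$ consists of all unassigned $z \in A_m \cap X_j$ for which $T_m(z, \ell_m(z)/2)$ meets $T_m(w, \ell_m(w)/2)$. We write
$$w_Q = w, \qquad \ell_Q = \ell_m(w), \qquad T_Q = T_m(w, \ell_Q/2).$$
By the triangle inequalities for $\kappa^{1/2}$ and $\rho^{1/2}$,
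\begin{equation} \label{eq:cluster}
N\kappa(z, w_Q) \leq 8m, \qquad \rho(z, w_Q) \leq 2\ell_Q, \qquad \ell_m(z) \leq \ell_Q, \qquad z \in Q.
\end{equation}
The tubes $T_Q$, $Q \in \mathcal{Q}_j$, are pairwise disjoint. Hence, by \eqref{eq:heavy}, every subfamily $\mathcal{F} \subset \mathcal{Q}_j$ satisfies
\begin{equation} \label{eq:packing}
\sum_{Q \in \mathcal{F}} 2^j \ell_Q \leq 2^{m+1} \sigma_j \Big( \bigcup_{Q \in \mathcal{F}} T_Q \Big).
\end{equation}

List the clusters of all the families $\mathcal{Q}_j$ in one sequence, so that $\ell_Q$ is non-increasing. Let $Y_Q$ be the union of $Q$ and all later clusters. Then $\ell_m \leq \ell_Q$ on $Y_Q$, and expanding the square shows that
\begin{equation} \label{eq:expand}
\|\Xi(A_m)\|^2 \leq 2 \sum_Q |\langle \Xi(Q), \Xi(Y_Q) \rangle|.
\end{equation}
Let $\Lambda = 2^{m/10}$ and $B_Q = B(w_Q, 8\Lambda \ell_Q)$. We treat the parts of $Y_Q$ outside and inside $B_Q$ separately.

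If $z \in Q$ and $z' \notin B_Q$, then $\rho(z,z') \geq \rho(w_Q, z')/4$ by \eqref{eq:cluster}. Thus \eqref{eq:kernel} and \eqref{eq:tail} give
\begin{equation} \label{eq:far}
\sum_Q |\langle \Xi(Q), \Xi(Y_Q \setminus B_Q) \rangle| \lesssim \sum_Q \sigma(Q) \frac{\Theta(w_Q)}{\Lambda} \lesssim 2^{-m/10} \int \Theta \, d\sigma.
\end{equation}

For the other part we need to control the overlap function $\Omega_j = \sum_{Q \in \mathcal{Q}_j} \chi_{B_Q}$. Let $\Gamma = 2^m \Lambda$. If $B_Q$ contains a point $z'$ of $X_{j'}$, then $B_Q \subset B(z', 32\Lambda\ell_Q)$. Hence $\sigma_{j'}(B_Q) \leq 32\Lambda 2^{j'} \ell_Q$, and by \eqref{eq:packing},
\begin{equation} \label{eq:overlap1}
\int \Omega_j \, d\sigma_{j'} \lesssim \Gamma \, 2^{j'-j} \sigma(X_j).
\end{equation}
When $j' > j$ we require a different bound. Suppose that $Q, Q' \in \mathcal{Q}_j$, $\ell_{Q'} \leq \ell_Q$, and $B_{Q'} \cap B_Q \neq \emptyset$. Then $T_{Q'} \subset B_{Q'} \subset B(w_Q, 72\Lambda\ell_Q)$. For fixed $Q$, \eqref{eq:packing} therefore shows that the sum of $\ell_{Q'}$ over all such $Q'$ is $\lesssim \Gamma \ell_Q$. Expand $\Omega_j^6$ as a sum over $Q_1, \ldots, Q_6$, ordered so that $\ell_{Q_1} \geq \cdots \geq \ell_{Q_6}$. In a non-zero term consecutive balls intersect, and the intersection of all six balls has measure at most $\sigma(B_{Q_6}) \leq 8\Lambda 2^j \ell_{Q_6}$. Summing successively over $Q_6, \ldots, Q_2$, and then using \eqref{eq:packing} once more, we find that
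$$\int \Omega_j^6 \, d\sigma \lesssim \Lambda \Gamma^5 \sum_{Q_1 \in \mathcal{Q}_j} 2^j \ell_{Q_1} \lesssim \Gamma^6 \sigma(X_j).$$
By H\"older's inequality,
\begin{equation} \label{eq:overlap2}
\int \Omega_j \, d\sigma_{j'} \lesssim \Gamma \, \sigma(X_j)^{1/6} \sigma(X_{j'})^{5/6}.
\end{equation}

Now let
$$\Sigma_{j,j'} = \sum_{Q \in \mathcal{Q}_j} |\langle \Xi(Q), \Xi(Y_Q \cap B_Q \cap X_{j'}) \rangle|.$$
By \eqref{eq:cluster}, Lemma~\ref{lem:tube} applies to each term. H\"older's inequality for the sum over $Q$ then gives
$$\Sigma_{j,j'} \lesssim m^2 \, 2^{-2m/3} \, 2^{(5j+4j')/9} \, \sigma(X_j)^{4/9} \left( \int \Omega_j \, d\sigma_{j'} \right)^{5/9}.$$
Observe that $2^{-2m/3} \Gamma^{5/9} = 2^{-m/18}$. For $j' \leq j$ we insert \eqref{eq:overlap1} and obtain
$$\Sigma_{j,j'} \lesssim m^2 \, 2^{-m/18} \, 2^{j'-j} s_j.$$
For $j' > j$ we insert \eqref{eq:overlap2} and obtain
$$\Sigma_{j,j'} \lesssim m^2 \, 2^{-m/18} \, 2^{(j-j')/54} s_j^{29/54} s_{j'}^{25/54}.$$
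In both cases $\Sigma_{j,j'} \lesssim m^2 2^{-m/18} 2^{-|j-j'|/54} (s_j + s_{j'})$, whence
$$\sum_{j,j'} \Sigma_{j,j'} \lesssim m^2 \, 2^{-m/18} \int \Theta \, d\sigma.$$
Together with \eqref{eq:expand} and \eqref{eq:far}, this proves \eqref{eq:goal}.
\end{proof}

\section{Maximal inequalities and convergence}
\begin{proof}[Proof of Theorem~\ref{thm:tauber}]
For $k \geq 0$, let $f^{(k)} = \sum_{2^k \leq n < 2^{k+1}} f_n$. We have that
$$S_L f(z) - f(r_L z) = \sum_{n \geq 1} (\chi_{[0,L]}(n) - r_L^n) f_n(z), \quad z \in \cBd.$$
Recall that $1 - r_L^n \leq n/L$ and $r_L^n \leq \exp(-n/L)$. On the block $2^k \leq n < 2^{k+1}$, both the supremum norm and the total variation of the multiplier $\chi_{[0,L]}(n) - r_L^n$ are therefore $\lesssim \min(2^k/L, L/2^k)$. Summation by parts in each block yields
$$|S_L f(z) - f(r_L z)| \lesssim \sum_{k \geq 0} \min(2^k/L, L/2^k) \, S^* f^{(k)}(z) \lesssim \sup_{k \geq 0} S^* f^{(k)}(z).$$
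Given $k_0$, partition $\cBd$ into Borel sets $E_0, \ldots, E_{k_0}$ such that the largest of the functions $S^* f^{(0)}, \ldots, S^* f^{(k_0)}$ equals $S^* f^{(k)}$ on $E_k$. We apply Proposition~\ref{prop:block} to $\nu|_{E_k}$, noting that $\Theta_{\nu|_{E_k}} \leq \Theta_\nu$. This gives
$$\int \max_{k \leq k_0} S^* f^{(k)} \, d\nu \lesssim \sum_{k \leq k_0} \|f^{(k)}\| \left( \int_{E_k} \Theta_\nu \, d\nu \right)^{1/2} \leq \|f\| \left( \int \Theta_\nu \, d\nu \right)^{1/2}.$$
The inequality follows by letting $k_0 \to \infty$. The function $\limsup_L |S_L f(z) - f(r_L z)|$ is unchanged when a polynomial is subtracted from $f$. Since the polynomials are dense, its integral with respect to $\nu$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
We have that
$$S^* f(z) \leq Rf(z) + \sup_{L \geq 1} |S_L f(z) - f(r_L z)|.$$
The first term is controlled by the first inequality of Lemma~\ref{lem:radial}. The second is controlled by Theorem~\ref{thm:tauber} and the second inequality of Lemma~\ref{lem:radial}.
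\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
The set $G = \{\zeta \in \Sd : S^* f(\zeta) > \lambda\}$ is open in $\Sd$. If $\nu$ is a probability measure of finite energy supported in $G$, then $\lambda \leq C \|f\| \En(\nu)^{1/2}$ by Theorem~\ref{thm:energy}. This proves the capacitary inequality, and it follows that $S^* g < \infty$ quasi-everywhere for every $g \in H^2_d$.

Choose positive numbers $c_n \uparrow \infty$ such that $g = \sum_n c_n f_n \in H^2_d$. By Dirichlet's test, $\sum_n f_n(\zeta) = \sum_n c_n^{-1} g_n(\zeta)$ converges whenever $S^* g(\zeta) < \infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:carleson}]
If $0 \leq h \in L^2(\mu)$, then $|\int p h \, d\mu| \leq c_\mu \|h\|_{L^2(\mu)} \|p\|$ for all polynomials $p$. That is, $\En(h \, d\mu)^{1/2} \leq c_\mu \|h\|_{L^2(\mu)}$. The inequality in (a) now follows from Theorem~\ref{thm:energy} by duality, and the convergence follows from Dirichlet's test as above.

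For (b), we use Jury's reproducing kernel proof of Littlewood's subordination principle \cite{Jury}. Since $b$ defines a contractive multiplier from $H^2(\mathbb{D}, \mathbb{C}^d)$ to $H^2(\mathbb{D})$, the kernel
$$k^b(u,u') = \frac{1 - \langle b(u), b(u') \rangle}{1 - u \overline{u'}}$$
is positive semi-definite on $\mathbb{D}$. So is $k^b(u,u') - h(u)\overline{h(u')}$, where $h = k^b(\cdot, 0)/k^b(0,0)^{1/2}$. Multiplying by the positive kernel $(1 - \langle b(u), b(u') \rangle)^{-1}$, we see that
$$\frac{1}{1 - u\overline{u'}} - \frac{h(u)\overline{h(u')}}{1 - \langle b(u), b(u') \rangle}$$
is positive semi-definite. This means that $\|h \cdot (p \circ b)\|_{H^2(\mathbb{D})} \leq \|p\|$ for all $p \in H^2_d$. Since $|h|^2 \geq (1 - |b(0)|)/(1 + |b(0)|)$, the image of Lebesgue measure under $b^*$ is a Carleson measure, and (a) applies.
\end{proof}

\section{Sharpness of the capacity condition}
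\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We may assume that $E \neq \emptyset$. Let $\mathcal{P}$ be the weak-star compact convex set of probability measures on $E$. For integers $0 \leq M < M'$ and $\nu \in \mathcal{P}$, consider the polynomial
$$g_\nu(z) = \sum_{M < n \leq M'} \int \langle z, w \rangle^n \, d\nu(w), \qquad \|g_\nu\|^2 = \sum_{M < n \leq M'} \iint \langle z, w \rangle^n \, d\nu(z) \, d\nu(w).$$
The norm $\|g_\nu\|$ depends continuously on $\nu$. For fixed $M$ and $\nu$ it increases to $\infty$ with $M'$, because $\En(\nu) = \infty$. Given $M$ and $\varepsilon > 0$, compactness thus provides an $M'$ such that $\|g_\nu\| > 1/\varepsilon$ for all $\nu \in \mathcal{P}$.

Let $\nu$ minimize $\|g_\nu\|$ over $\mathcal{P}$. For $\zeta \in E$, compare $\nu$ with $(1-t)\nu + t\delta_\zeta$ and let $t \to 0^+$, to see that
$$\mre g_\nu(\zeta) = \mre \langle g_\nu, g_{\delta_\zeta} \rangle \geq \|g_\nu\|^2.$$
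Hence $p = g_\nu/\|g_\nu\|^2$ satisfies $\|p\| < \varepsilon$ and $\mre p \geq 1$ on $E$.

By repeating this construction, we obtain integers $0 = M_0 < M_1 < \cdots$ and polynomials $p_k$, $k \geq 1$, containing only degrees in $(M_{k-1}, M_k]$, such that $\|p_k\| < 2^{-k}$ and $\mre p_k \geq 1$ on $E$. Then $f = \sum_k p_k \in H^2_d$, and $\mre S_{M_k} f \geq k$ on $E$ for every $k$.
\end{proof}

\end{document}
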